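\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cL{\mathcal{L}}
\def\cD{\mathcal{D}}
\def\cO{\mathcal{O}}
\def\ba{\mathbf{a}}
\def\bb{\mathbf{b}}
\def\phi{\varphi}
\def\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\spann}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title[Recovery of Osgood continuous coefficients]{Recovery of Osgood continuous coefficients from partial Dirichlet-to-Neumann data}
\author{Claude}
\date{Autonomous unpublished manuscript}

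\begin{document}

\begin{abstract}
A formally symmetric second order elliptic expression is considered on a bounded or unbounded Lipschitz domain in $\R^n$, $n\geq2$. Its leading coefficients are only assumed to satisfy an Osgood condition, so that they may be log-Lipschitz, and its lower order coefficients are bounded. Two results are proved. (i) The Dirichlet-to-Neumann map on an arbitrary open piece of the boundary, as a function of the spectral parameter, determines the domain and the expression up to a change of variables and a gauge factor. (ii) The associated wave equation has the unique continuation property in optimal time. For $n\geq3$ the Osgood condition in (ii) is sharp.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^n$, $n\geq2$, be a Lipschitz domain which carries a positive density $m$ and the elliptic differential expression
\begin{equation}\label{expression}
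 \cL=-\sum_{j,k=1}^n\partial_ja_{jk}\partial_k+\sum_{j=1}^n\big(a_j\partial_j-\partial_j\overline a_j\big)+a .
\end{equation}
We give $L^2(\Omega)$ the inner product $(u,v)=\int_\Omega u\overline v\,m\,dx$. The restriction of the form
\[
 \Phi(u,v)=\int_\Omega\Big(\sum_{j,k}a_{jk}\partial_ku\,\overline{\partial_jv}+\sum_j\big(a_j(\partial_ju)\overline v+\overline a_ju\,\overline{\partial_jv}\big)+au\overline v\Big)dx
\]
to $H^1_0(\Omega)$ defines the selfadjoint \emph{Dirichlet operator} $A=m^{-1}\cL$. For an open subset $\omega$ of $\partial\Omega$ let $H^{1/2}_\omega$ be the space of $H^{1/2}$-functions with compact support in $\omega$, and let $H^1_\omega(\Omega)=\{u\in H^1(\Omega):u|_{\partial\Omega}\in H^{1/2}_\omega\}$. For $\lambda$ in the resolvent set $\rho(A)$ the \emph{Dirichlet-to-Neumann map} on $\omega$ is given by
\begin{equation}\label{DN}
 (M(\lambda)\phi,\psi)=\Phi(u_\lambda,v)-\lambda(u_\lambda,v),\qquad\phi,\psi\in H^{1/2}_\omega,
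\end{equation}
where $u_\lambda,v\in H^1_\omega(\Omega)$ have traces $\phi,\psi$ and $\cL u_\lambda=\lambda mu_\lambda$. For $m=1$ and Lipschitz continuous $a_{jk},a_j$, Behrndt and Rohleder \cite[Theorem~1.3]{BR12} proved that the function $M$ determines $A$ up to unitary equivalence. Our purpose is to show that the unitary operator is necessarily a change of variables followed by a multiplication, and to show this below Lipschitz regularity.

The question goes back to Calder\'on \cite{C80}, who asked whether $M(0)$ determines a conductivity. With data on the whole boundary this is known for Lipschitz scalar conductivities if $n\geq3$ \cite{SU87,CR16}, and for bounded measurable ones if $n=2$ \cite{AP06}. Real-analytic metrics are determined by partial data \cite{LU01}. For $n\geq3$ the same has recently been announced for smooth metrics \cite{OA26a}, along with a counterexample for bounded measurable conductivities \cite{OA26b}. When $\lambda$ is allowed to vary one arrives at Gelfand's inverse spectral problem. In the smooth case it was solved by the boundary control method of Belishev and Kurylev \cite{B87,BK92,KKL01} together with Tataru's unique continuation theorem \cite{T95}. Metrics in the Zygmund class $C^2_*$ were treated in \cite{AKKLT04}. The lowest regularity reached so far appears to be that of Honda and Lu \cite{HL26}, who recover a compact $\mathrm{RCD}(K,N)$ space with a Lipschitz Riemannian regular part from its heat kernel on an open set. Their lower Ricci curvature bound prevents geodesics from branching. For general Lipschitz coefficients on Lipschitz domains we know only of results on unitary equivalence: \cite{BR12}, its extension to unbounded domains \cite{BR20}, and the work of Ouhabaz \cite{O18}, which covers other boundary conditions and, for $n=2$, bounded measurable coefficients.

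We impose no curvature bound and no differentiability. An \emph{Osgood modulus} is a continuous, concave, strictly increasing function $\mu:[0,\infty)\to[0,\infty)$ with $\mu(0)=0$ and
\begin{equation}\label{osgood}
 \int_0^1\frac{dh}{\mu(h)}=\infty .
\end{equation}
Examples are given near $0$ by $h$, $h\log\frac1h$ and $h\log\frac1h\log\log\frac1h$.

\begin{assumption}\label{A1}
All coefficients and $m$ are bounded and measurable, $a$ and $m$ are real, and $\ba=(a_{jk})$ is Hermitian. There are a constant $E>0$ and an Osgood modulus $\mu$ such that $m\geq E$, $\Real\ba:=(\Real a_{jk})\geq EI$, and
\[
 |\ba(x)-\ba(x')|+|m(x)-m(x')|\leq\mu(|x-x'|),\qquad x,x'\in\overline\Omega .
\]
\end{assumption}

The inaccessible part of the boundary need not be known.

\begin{assumption}\label{A2}
$\Omega_1,\Omega_2\subset\R^n$, $n\geq2$, are connected, possibly unbounded open sets which near each boundary point are the region above a Lipschitz graph. The nonempty set $\omega$ is a relatively open subset of both $\partial\Omega_1$ and $\partial\Omega_2$.
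\end{assumption}

The coefficients define the continuous Riemannian metric $g=m(\Real\ba)^{-1}$. Let $d(x,y)$ be the infimum of the $g$-lengths of piecewise $C^1$ paths from $x$ to $y$ in $\Omega$. On a Lipschitz domain $d$ extends continuously to a metric on $\overline\Omega$. Our first main result describes all pairs of expressions with the same data.

\begin{theorem}\label{uniqueness}
Let $\Omega_1,\Omega_2,\omega$ satisfy Assumption~\ref{A2}. For $i=1,2$ let $\cL_i,m_i$ satisfy Assumption~\ref{A1} on $\Omega_i$, and let $\Phi_i,A_i,M_i,g_i,d_i$ be the associated objects. Let $\cD\subset\rho(A_1)\cap\rho(A_2)$ accumulate at a point of $\rho(A_1)\cap\rho(A_2)$. Then the following are equivalent.
\begin{enumerate}
\item[(i)] $(M_1(\lambda)\phi,\psi)=(M_2(\lambda)\phi,\psi)$ for all $\lambda\in\cD$ and $\phi,\psi\in H^{1/2}_\omega$.
\item[(ii)] There are an isometry $F$ of $(\overline\Omega_1,d_1)$ onto $(\overline\Omega_2,d_2)$ with $F|_\omega=\mathrm{id}$ and a measurable function $\kappa$ on $\Omega_1$ such that
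\[
 Jv=\kappa\cdot(v\circ F)
\]
is unitary from $L^2(\Omega_2)$ onto $L^2(\Omega_1)$, maps $H^1_\omega(\Omega_2)$ onto $H^1_\omega(\Omega_1)$, and satisfies
\[
 (Jv)|_\omega=v|_\omega,\qquad\Phi_1(Ju,Jv)=\Phi_2(u,v),\qquad u,v\in H^1_\omega(\Omega_2).
\]
\end{enumerate}
In this case $A_1J=JA_2$, the map $F:\Omega_1\to\Omega_2$ is locally bi-Lipschitz, $\kappa\in H^1_{\rm loc}(\Omega_1)$, and almost everywhere
\begin{equation}\label{laws}
 g_1=F'^{\top}(g_2\circ F)F',\qquad|\kappa|^2m_1=(m_2\circ F)\,|\det F'| .
\end{equation}
\end{theorem}

This contains the uniqueness theorems for the Dirichlet operator in \cite{BR12,BR20}. To our knowledge the implication (i)$\Rightarrow$(ii) is new already under the hypotheses of \cite{BR12}. On a bounded domain unitary equivalence only says that the eigenvalues agree with their multiplicities, whereas (ii) identifies the coefficients, as in the following cases.

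\begin{corollary}\label{cor}
Suppose that (i) holds in Theorem~\ref{uniqueness}.
\begin{enumerate}
\item[(a)] If $\cL_i=-\nabla\cdot\ba_i\nabla$ with real matrices $\ba_i$, then $\kappa=1$ and
\[
 \ba_2\circ F=\frac{F'\ba_1F'^\top}{|\det F'|},\qquad m_2\circ F=\frac{m_1}{|\det F'|}.
\]
\item[(b)] If $\Omega_1=\Omega_2$ and $g_1=g_2$, then $F=\mathrm{id}$.
\item[(c)] If $\Omega_1=\Omega_2$, $m_1=m_2=1$ and $\cL_i=-\nabla\cdot\sigma_i\nabla$ with scalar functions $\sigma_i$, then $\sigma_1=\sigma_2$.
\end{enumerate}
\end{corollary}

The second main result is the analytic basis of the first. For $C^1$ leading coefficients it is Tataru's theorem \cite{T95}; a Lipschitz version is used in \cite{HL26}.

\begin{theorem}\label{ucp}
Let Assumption~\ref{A1} hold on an arbitrary connected open set $\Omega\subset\R^n$, and let $\cO\subset\Omega$ be open and nonempty. If $u\in H^1_{\rm loc}((-T,T)\times\Omega)$ is a weak solution of
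\[
 m\,\partial_t^2u+\cL u=0
\]
which vanishes on $(-T,T)\times\cO$, then $u$ vanishes on $\{(t,x):|t|+d(x,\cO)<T\}$.
\end{theorem}

For $n\geq3$ condition \eqref{osgood} cannot be relaxed in Theorem~\ref{ucp}. Indeed, for each modulus which violates it, Mandache \cite{M96} constructed a real symmetric elliptic matrix with this modulus and a nonzero solution of $\nabla\cdot\ba\nabla u=0$ which vanishes on a half-space. Elliptic unique continuation under Osgood conditions is due to Tarama \cite{T97} and Jeznach \cite{J25}. We do not know whether \eqref{osgood} is necessary in Theorem~\ref{uniqueness}, and we make no claim about data at a single value of $\lambda$.

The proof of Theorem~\ref{ucp} builds on several known ideas. The passage to an elliptic equation by a Gaussian transform in time is that of Robbiano \cite{R91}. Gaussian smoothing combined with a maximum principle in a complex variable is central in \cite{T95,RZ98}, and our subharmonicity argument is of the type used for Holmgren's theorem in \cite{S82}. Smallness at low frequencies is propagated in steps in \cite{BKL16,LL19}, and a scale by scale use of \eqref{osgood} occurs for elliptic equations in \cite{J25}. What we add is a propagation step with almost optimal speed which involves the modulus of continuity at only one scale $h$. It advances a front by a multiple of $h/\mu(h)$, and \eqref{osgood} makes the sum of these advances diverge.

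In the proof of Theorem~\ref{uniqueness} the unitary operator is the one constructed in \cite{BR12}. Its localization by waves is the boundary control method, and the family of distance functions which we use is modelled on Belishev's wave spectrum and eikonal algebra \cite{B13,BD14}. The usual proof that distance functions separate points relies on the non-branching of geodesics. We replace it by Proposition~\ref{rigidity}, which holds for every continuous metric and is similar in spirit to Newman's theorem on small orbits \cite{N31}. It also removes the need to determine the coefficients on $\omega$ beforehand.

Section~\ref{proofs} contains the proofs. An appendix collects the standard facts on forms, distances and finite propagation speed which they use.

\section{Proofs of Theorem~\ref{uniqueness} and Theorem~\ref{ucp}}\label{proofs}

We begin with three local statements which lead to Theorem~\ref{ucp}, and then turn to the inverse problem.

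Until the end of the proof of Theorem~\ref{ucp}, all $L^2$-norms refer to Lebesgue measure. Matrices carry the operator norm, and $B_R=B(0,R)\subset\R^n$. For a bounded Hilbert space valued function $u$ on $\R$ put
\[
 (G_hu)(z)=\frac1{\sqrt\pi\,h}\int_\R e^{-(z-t)^2/h^2}u(t)\,dt,\qquad z\in\C,\ h>0 .
\]
This is an entire function. On the real line $G_h$ does not increase the supremum norm, and $G_hG_{h'}=G_{\sqrt{h^2+h'^2}}$. The mass of its kernel outside $[-\ell,\ell]$ is at most $e^{-\ell^2/h^2}$. We set $G_0=I$.

Fix $c_0\in(0,1)$, which will eventually tend to $1$. Write $y=(s,x)\in\R\times\R^n$ and
\[
 \beta=c_0^{-2},\quad\alpha=\frac{\beta-1}4,\quad p(\xi)=\beta\xi^2-2\xi,\quad\Psi(y)=p(x_n)-s^2-\alpha|y|^2 .
\]
The leading coefficient of $-m\partial_s^2+\cL$ is the Hermitian matrix $\bb=\operatorname{diag}(m,\ba)$. In the next two lemmas we do not use Assumption~\ref{A1}, but only the following conditions on $B_1$:
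\begin{equation}\label{scale}
\begin{gathered}
 |\bb-I|\leq\eta,\qquad|(a_1,\dots,a_n)|\leq1,\qquad|a|\leq1,\\
 |\bb(x)-\bb(x')|\leq\eta N^{-1/2}\quad\text{whenever }|x-x'|\leq N^{-1/2}.
\end{gathered}
\end{equation}
In these two lemmas all constants, and the meaning of ``large $N$'', depend only on $n$ and $c_0$.

The first lemma is a Carleman estimate. It is obtained by freezing coefficients as in \cite[Chapter~VIII]{H63}; for right-hand sides in divergence form compare \cite{IP03}. We include the proof because the dependence on \eqref{scale} alone is essential.

\begin{lemma}\label{carleman}
There exist $r\in(0,\frac1{2\beta})$, $\eta\in(0,\frac12)$ and $C$ such that the following holds for large $N$. If \eqref{scale} is satisfied, $Y=\{|y|<r\}$, and $v\in H^1(Y)$ solves $-m\partial_s^2v+\cL v=f\in L^2(Y)$, then
\begin{multline}\label{carl}
 \big\|e^{N\Psi}(|v|+|\nabla v|)\big\|_{L^2(|y|<r/2)}\\
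 \leq CN\Big(\|e^{N\Psi}f\|_{L^2(Y)}+\|e^{N\Psi}v\|_{L^2(r/2<|y|<r)}\Big).
\end{multline}
\end{lemma}

\begin{proof}
All derivatives in this proof are taken in $y$.

{\bf Step 1.} We start with the Laplacian. The constant Hessian $H$ of $\Psi$ satisfies $H\geq-(2+2\alpha)I$, and $\nabla\Psi(0)$ is an eigenvector of length $2$ with eigenvalue $2+6\alpha$. With $\nu=2+3\alpha$ we can therefore fix $r<1/(2\beta)$ such that
\begin{equation}\label{convex}
 H+\nu I>0,\qquad H\nabla\Psi\cdot\nabla\Psi>\nu|\nabla\Psi|^2+\alpha\quad\text{for }|y|\leq2r .
\end{equation}
The operator $P=-e^{N\Psi}\Delta e^{-N\Psi}$ has the symmetric part $P_+=-\Delta-N^2|\nabla\Psi|^2$ and the antisymmetric part $P_-=2N\nabla\Psi\cdot\nabla+N\Delta\Psi$. Their commutator is
\[
 [P_+,P_-]=-4N\nabla\cdot H\nabla+4N^3H\nabla\Psi\cdot\nabla\Psi .
\]
For $w\in C_0^\infty(2Y)$ and large $N$ it follows from \eqref{convex} that
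\begin{equation}\label{flat}
\begin{split}
 \|Pw\|^2&\geq\|P_+w\|^2-4\nu N\int P_+w\,\overline w\,dy+4\alpha N^3\|w\|^2\\
 &\geq(4\alpha N^3-4\nu^2N^2)\|w\|^2\geq\alpha N^3\|w\|^2 .
\end{split}
\end{equation}

{\bf Step 2.} Put $[v]=N\|e^{N\Psi}v\|+\|e^{N\Psi}\nabla v\|$. Let $v\in H^1(Y)$ have compact support, and let $-\Delta v=f_0+\nabla\cdot f_1$ with compactly supported $f_0,f_1\in L^2(Y)$. We claim that
\begin{equation}\label{div}
 [v]\leq C\big(N^{-1/2}\|e^{N\Psi}f_0\|+N^{1/2}\|e^{N\Psi}f_1\|\big).
\end{equation}
The function $w=e^{N\Psi}v$ satisfies $Pw=w_0+\nabla\cdot w_1$, where $w_1=e^{N\Psi}f_1$ and $w_0=e^{N\Psi}(f_0-N\nabla\Psi\cdot f_1)$. Set $Z=N^{-1}\|w_0\|+\|w_1\|$. Testing the equation with $w$ gives $\|\nabla w\|\leq C(N\|w\|+Z)$. Let $Q$ be convolution with a standard mollifier of radius $(LN)^{-1}$. Since $N\|w-Qw\|\leq\|\nabla w\|/L$, a large fixed $L$ yields
\[
 N\|w\|+\|\nabla w\|\leq C(N\|Qw\|+Z).
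\]
Over a distance $1/N$ the coefficients $N\nabla\Psi$ and $N^2|\nabla\Psi|^2$ of $P$ vary by at most $C$ and $CN$, respectively. Hence $\|[P,Q]w\|\leq C(N\|w\|+\|\nabla w\|)$. Moreover $\|QPw\|\leq CNZ$. Now \eqref{flat} gives
\[
 N\|Qw\|\leq CN^{1/2}Z+CN^{-1/2}(N\|w\|+\|\nabla w\|),
\]
and \eqref{div} follows for large $N$.

The same estimate holds uniformly for $-\nabla\cdot\bb_0\nabla$ in place of $-\Delta$, if $\bb_0$ is a constant Hermitian matrix sufficiently close to $I$. Indeed, only $\Real\bb_0$ contributes to this operator. The substitution $y=(\Real\bb_0)^{1/2}y'$ turns it into $-\Delta$, keeps $\Psi$ quadratic, and preserves the strict inequalities \eqref{convex}.

{\bf Step 3.} Next let $-\nabla\cdot\bb\nabla v=f_0+\nabla\cdot f_1$, with compact supports as before. For $\Lambda\geq1$ take real smooth functions $\chi_i$ with $\sum\chi_i^2=1$ and $|\nabla\chi_i|\leq CN^{1/2}/\Lambda$, whose supports have bounded overlap and diameter at most $C\Lambda N^{-1/2}$. Let $\bb_i$ be a value of $\bb$ on $Y\cap\supp\chi_i$. On this set $|\bb-\bb_i|\leq C\Lambda\eta N^{-1/2}$ by \eqref{scale}. We have
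\begin{align*}
 -\nabla\cdot\bb_i\nabla(\chi_iv)={}&\chi_if_0-\nabla\chi_i\cdot(f_1+\bb\nabla v)\\
 &+\nabla\cdot\big(\chi_if_1-v\,\bb\nabla\chi_i+(\bb-\bb_i)\nabla(\chi_iv)\big).
\end{align*}
Apply Step 2 to each $\chi_iv$ and add the squares. As $\sum[\chi_iv]^2$ is comparable to $[v]^2$, we obtain \eqref{div} with the extra term $C(\Lambda^{-1}+\Lambda\eta)[v]$ on the right, where $C$ is independent of $\Lambda$ and $\eta$. This term is absorbed if first $\Lambda$ is chosen large and then $\eta$ small. The lower order terms of $\cL$ change $f_0$ by $O(|v|+|\nabla v|)$ and $f_1$ by $O(|v|)$. They contribute $CN^{-1/2}[v]$, which is absorbed as well. Thus \eqref{div} holds for $-m\partial_s^2+\cL$.

{\bf Step 4.} For $v$ as in the lemma apply Step 3 to $\chi v$, where $\chi\in C_0^\infty(Y)$ equals $1$ for $|y|\leq2r/3$. Here $f_0=\chi f+O(|\nabla\chi|(|v|+|\nabla v|))$ and $f_1=O(|\nabla\chi||v|)$. Let $\zeta$ be a real cutoff function, supported in $r/2<|y|<r$ and equal to $1$ on $\supp\nabla\chi$. Testing the equation for $v$ with $\zeta^2e^{2N\Psi}v$ shows that $\|\zeta e^{N\Psi}\nabla v\|$ is bounded by the right-hand side of \eqref{carl}. This proves \eqref{carl}.
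\end{proof}

From now on $r$ and $\eta$ are those of Lemma~\ref{carleman}. The next lemma is the propagation step. If a wave is very small on one side of a timelike hyperplane, then its Gaussian mean is small slightly beyond that hyperplane.

\begin{lemma}\label{onestep}
There exists $\delta\in(0,1)$ such that the following holds for large $N$ and all $c\in[-c_0,c_0]$. Assume \eqref{scale}. Let $u\in C^2(\R;H^1(B_1))$ be bounded together with its first two derivatives, and let $mu''+\cL u=f\in C(\R;L^2(B_1))$. Suppose that $\|u(t)\|_{L^2(B_1)}\leq1$ and $\|f(t)\|_{L^2(B_1)}\leq1$ for all $t$, and that
\begin{equation}\label{small}
 \|f(t)\|_{L^2(B_1)}\leq e^{-4N},\quad\|u(t)\|_{L^2(B_1\cap\{x_n<ct-\delta\})}\leq e^{-4N}\quad\text{for }|t|\leq3 .
\end{equation}
Then $\|(G_{N^{-1/2}}u)(0)\|_{L^2(B_\delta)}\leq e^{-\delta N}$.
\end{lemma}

\begin{proof}
Write $G=G_{N^{-1/2}}$, $\vartheta=\alpha r^2/8$ and $r_1=\vartheta/40$. Then $2\vartheta<1$ and $r_1<r/4$. We will choose $\delta\leq r_1$. Put
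\[
 W(z)=e^{Nz^2}(Gu)(z)=\sqrt{N/\pi}\int_\R e^{N(2zt-t^2)}u(t)\,dt .
\]
Split $u=u_0+u_1$, where $u_0$ equals $u$ on $\{|t|\leq3,\ ct\leq x_n+\delta\}$ and is zero elsewhere. By \eqref{small} and the Gaussian tail bound,
\begin{equation}\label{negligible}
 \|(Gu_1)(\tau+is)\|,\ \|(Gf)(\tau+is)\|\leq2e^{N(s^2-4)},\qquad|\tau|\leq1,\ s\in\R .
\end{equation}

{\bf Step 1.} We show that
\begin{equation}\label{gain}
 \|W(c+is)\|_{L^2(B_{r_1})}\leq e^{-\vartheta N},\qquad|s|\leq r_1,
\end{equation}
and in this step we only assume \eqref{small} for some $\delta\leq4r_1$. The function $v(s,\cdot)=(Gu)(c+is)$ solves $-m\partial_s^2v+\cL v=(Gf)(c+is)$. The polynomial $p$ decreases on $(-\infty,1/\beta]$, and $|p'|\leq4$ on $[-1/\beta,1/\beta]$. Since $\beta c^2\leq1$, for $|x|<r$ and $ct\leq x_n+4r_1$ we get
\[
 (c-t)^2\geq c^2+p(ct)\geq c^2+p(x_n+4r_1)\geq c^2+p(x_n)-16r_1 .
\]
Consequently
\[
 \big\|e^{N(p(x_n)-s^2)}(Gu_0)(c+is)\big\|_{L^2(B_r)}\leq6\sqrt N\,e^{N(16r_1-c^2)} .
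\]
As $p(x_n)\leq2$ on $B_r$, the same norms of $Gu_1$ and $Gf$ are at most $2e^{-2N}$ by \eqref{negligible}. For $|y|>r/2$ we have $\Psi\leq p(x_n)-s^2-2\vartheta$. Hence the right-hand side of \eqref{carl} is at most $CN^2e^{N(16r_1-c^2-2\vartheta)}$.

The cylinder $(-r_1,r_1)\times B_{r_1}$ lies in $\{|y|<r/2\}$, and $\Psi\geq-4r_1$ there. So the $H^1$-norm of $v$ on this cylinder is at most $CN^2e^{-N(c^2+3\vartheta/2)}$. The Sobolev inequality in $s$ and the bound $|e^{N(c+is)^2}|\leq e^{Nc^2}$ give \eqref{gain} for large $N$.

{\bf Step 2.} Now let $\delta\leq r_1$. If $|c|\leq r_1$, then \eqref{small} also holds with $(c,\delta)$ replaced by $(0,4r_1)$, and \eqref{gain} at $s=0$ proves the lemma. Otherwise we may assume $c>0$ after reversing time. We regard $W$ as a function with values in $L^2(B_\delta)$ on the rectangle
\[
 -2\sqrt\delta\leq\tau\leq c,\qquad|s|\leq r_1,\qquad z=\tau+is .
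\]
For $\tau\leq0$ we have $\|W(z)\|\leq e^{N\tau^2}\leq e^{4\delta N}$. For $0\leq\tau\leq c$ and $|x|<\delta$ we have $\tau t=(\tau/c)\,ct\leq2\delta$ wherever $u_0\neq0$. Together with \eqref{negligible} this gives $\|W\|\leq2e^{4\delta N}$ on the whole rectangle. With $k=\pi/(2r_1)$, the harmonic function
\[
 \Xi(\tau+is)=\frac{\sinh(k(\tau+2\sqrt\delta))\cos(ks)}{\sinh(2k)}
\]
is at most $1$ on the side $\tau=c$ and vanishes on the other three sides. Since $\log\|W\|$ is subharmonic, \eqref{gain} and the maximum principle yield
\[
 \log\|W(0)\|\leq\log2+4\delta N-\vartheta N\,\Xi(0).
\]
Here $\Xi(0)\geq2k\sqrt\delta/\sinh(2k)$, and $k,\vartheta$ do not depend on $\delta$. We fix $\delta$ so small that $\vartheta\,\Xi(0)\geq6\delta$. Then $\|(Gu)(0)\|=\|W(0)\|\leq2e^{-2\delta N}\leq e^{-\delta N}$ for large $N$.
\end{proof}

The bound obtained in Lemma~\ref{onestep} is weaker than the bound assumed, so each further application needs a coarser scale. The Osgood condition ensures that the scales still suffice to cover a fixed distance.

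\begin{proposition}\label{local}
Let Assumption~\ref{A1} and $|\bb-I|\leq\eta$ hold on $B_{2R}$, and let $0<R_0<R<c_0T$. If $u\in C^2((-T,T);H^1(B_{2R}))$ solves $mu''+\cL u=0$ and vanishes on $(-T,T)\times B_{R_0}$, then $u(0)=0$ on $B_R$.
\end{proposition}

\begin{proof}
Put $T_1=R/c_0$ and choose $\ell>0$ with $T_1+2\ell<T$. After multiplying $u$ by a cutoff function of $t$ and by a positive constant, we may assume the following: $u$ has compact support in time, vanishes on $\R\times B_{R_0}$, and solves $mu''+\cL u=f$ on $\R$, where $f(t)=0$ for $|t|\leq T_1+2\ell$; the $L^2(B_{2R})$-norms of $u(t)$ and $f(t)$ are at most $1$. Fix $b\in(0,R)$ and set
\[
 \Theta(t,x)=|x|+c_0\sqrt{t^2+b^2}.
\]

{\bf Step 1.} We choose the scales. Fix $q\geq2$ with $\delta q^2\geq8$, and for large $k$ define $h_k$ by $\mu(h_k)=q^{-k}$. Concavity gives $h_{k+1}\leq h_k/q$. Since $\int_{h_{k+1}}^{h_k}dh/\mu(h)\leq q^{k+1}h_k$, condition \eqref{osgood} implies $\sum q^kh_k=\infty$. For $0<\eta'\leq\eta$ put
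\[
 \eps_k=\eta'q^kh_k,\qquad N_k=(\eta'q^k)^2 .
\]
The sequence $(\eps_k)$ is nonincreasing. We can therefore fix $\eta'$ so small that, for all $k$, we have $\eps_k\leq\min\{1,R_0/2,\ell/3\}$, $\eps_k|(a_1,\dots,a_n)|\leq1$, $\eps_k^2|a|\leq1$, and
\begin{equation}\label{taylor}
 \Theta(t_*+\eps_kt,x_*+\eps_kx)\leq\Theta(t_*,x_*)+\eps_k\nabla\Theta(t_*,x_*)\cdot(t,x)+\tfrac12\delta\eps_k
\end{equation}
whenever $|x_*|\geq R_0$, $|t|\leq3$ and $|x|\leq1$. Since $\sum1/N_k<\infty$, we may discard all indices with $\eps_k<1/N_k$ without losing the divergence of $\sum\eps_k$. After relabelling,
\begin{equation}\label{scales}
\begin{gathered}
 h_k=\eps_kN_k^{-1/2},\qquad\mu(h_k)\leq\eta N_k^{-1/2},\qquad\eps_k\geq1/N_k,\\
 N_{k+1}\geq q^2N_k,\qquad h_{k+1}\leq h_k/2,\qquad\textstyle\sum_k\eps_k=\infty .
\end{gathered}
\end{equation}

{\bf Step 2.} Let $j$ be large and choose $l>j$ with $\frac\delta2\sum_{k=j}^{l-1}\eps_k\geq R$. Starting from $u_l=u$, $f_l=f$ and $\theta_l=0$, define for $k=l-1,\dots,j$
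\[
 u_k=G_{h_k}u_{k+1},\qquad f_k=G_{h_k}f_{k+1},\qquad\theta_k=\min\{R,\theta_{k+1}+\tfrac12\delta\eps_k\}.
\]
Then $mu_k''+\cL u_k=f_k$, the norms of $u_k(t)$ and $f_k(t)$ are at most $1$, and $u_k=0$ on $\R\times B_{R_0}$. We prove by downward induction that
\begin{equation}\label{induction}
 \|u_k(t)\|_{L^2(\{\Theta(t,\cdot)<\theta_k\})}\leq e^{-\delta N_k/2},\qquad t\in\R .
\end{equation}
For $k=l$ the set is empty. Assume \eqref{induction} for $k+1$, and note that $e^{-\delta N_{k+1}/2}\leq e^{-4N_k}$. Take $(t_*,x_*)$ with $\Theta(t_*,x_*)<\theta_k$ and $|x_*|\geq R_0$. Then $|t_*|<T_1$ and $|x_*|<R$. Rotate the space coordinates so that $x_*/|x_*|=e_n$, and put $c=-\partial_t\Theta(t_*,x_*)\in[-c_0,c_0]$. We check the hypotheses of Lemma~\ref{onestep}, with $N=N_k$, for
\[
 \widetilde u(t,x)=\eps_k^{n/2}u_{k+1}(t_*+\eps_kt,x_*+\eps_kx).
\]
The rescaled coefficients satisfy \eqref{scale} by Step 1. If $|t|\leq3$, $|x|<1$ and $x_n<ct-\delta$, then the right-hand side of \eqref{taylor} is less than $\theta_k-\delta\eps_k/2\leq\theta_{k+1}$. This gives the bound on $\widetilde u$ in \eqref{small}. Furthermore $f_{k+1}=G_hf$ for some $h\leq h_k$, so that
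\[
 \|f_{k+1}(t)\|\leq e^{-\ell^2/h_k^2}\leq e^{-4N_k},\qquad|t|\leq T_1+\ell .
\]
Rescaling multiplies the norm of the source by $\eps_k^2\leq1$, so the other bound in \eqref{small} holds too. Lemma~\ref{onestep} now gives
\[
 \|u_k(t_*)\|_{L^2(B(x_*,\delta\eps_k))}\leq e^{-\delta N_k}.
\]
For fixed $t_*$ the set of all such $x_*$ is covered by at most $(3R/(\delta\eps_k))^n\leq(3RN_k/\delta)^n$ of these balls. Hence \eqref{induction} holds for $k$, provided $j$ exceeds a bound which does not depend on $l$.

{\bf Step 3.} We have $\theta_j=R$ and $u_j=G_hu$ for some $h\leq2h_j$. Thus \eqref{induction} gives $\|(G_hu)(0)\|_{L^2(B_{R-b})}\leq e^{-\delta N_j/2}$. Let $j\to\infty$ and then $b\to0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{ucp}}]
After mollifying in $t$, which decreases $T$ by an arbitrarily small amount, we may assume that $u$ is smooth in $t$ with values in $H^1_{\rm loc}(\Omega)$. Let $x\in\Omega$ and $L>d(x,\cO)$, and join a point of $\cO$ to $x$ by a path of length less than $L$.

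At a point $z$ of the path, divide the equation by $m(z)$ and pass to the coordinates $g(z)^{1/2}(\,\cdot-z)$. Then subtract the constant antisymmetric matrix $i\Imag\ba(0)$ from the new leading coefficient, which does not alter the equation. We obtain $\bb(0)=I$, and Assumption~\ref{A1} persists with a multiple of $\mu$. There is $R_1>0$, independent of $z$, such that the coefficients satisfy the hypotheses of Proposition~\ref{local} for all $R\leq R_1$.

Choose points $z_0\in\cO,z_1,\dots,z_l=x$ on the path such that the numbers $\ell_j=|g(z_j)^{1/2}(z_{j+1}-z_j)|$ satisfy $0<\ell_j<c_0R_1$ and $\sum\ell_j<L$. Suppose that $u$ vanishes in a fixed neighbourhood of $z_j$ for $|t|<T'$. Proposition~\ref{local} with $R=\ell_j/c_0$, applied to time translates of $u$, shows that $u$ vanishes in a fixed neighbourhood of $z_{j+1}$ for $|t|<T'-\ell_j/c_0^2$. Hence $u$ vanishes near $x$ for $|t|<T-L/c_0^2$. Let $c_0\to1$ and $L\to d(x,\cO)$.
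\end{proof}

We come to the inverse problem. In what follows $\Omega$ is one of the domains in Assumption~\ref{A2}, Assumption~\ref{A1} holds, and $L^2(\Omega)$ carries the weight $m$. Replacing $\cL_i$ by $\cL_i+\lambda_0m_i$ and $\cD$ by $\cD+\lambda_0$ affects none of the statements in Theorem~\ref{uniqueness}. By G\aa rding's inequality (see the Appendix) we may therefore assume that $\Phi$ is coercive on $H^1_0(\Omega)$ and that $A\geq1$.

For $\phi\in H^{1/2}_\omega$ the Lax--Milgram lemma then provides a unique $\gamma\phi\in H^1_\omega(\Omega)$ with trace $\phi$ and $\cL\gamma\phi=0$. The decomposition
\begin{equation}\label{decomp}
 H^1_\omega(\Omega)=H^1_0(\Omega)\dotplus\gamma H^{1/2}_\omega
\end{equation}
is orthogonal with respect to $\Phi$. The following formula is a form of \cite[Lemma~2.4]{BR12}.

\begin{lemma}\label{weyl}
For $\lambda\in\rho(A)$ the map $M(\lambda)$ in \eqref{DN} is well-defined, and
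\[
 (M(\lambda)\phi,\psi)=\Phi(\gamma\phi,\gamma\psi)-\lambda(\gamma\phi,\gamma\psi)-\lambda^2\big((A-\lambda)^{-1}\gamma\phi,\gamma\psi\big).
\]
\end{lemma}

\begin{proof}
The function $u_\lambda=\gamma\phi+\lambda(A-\lambda)^{-1}\gamma\phi$ has trace $\phi$ and solves $\cL u_\lambda=\lambda mu_\lambda$. It is the only such function since $\lambda\in\rho(A)$. The right-hand side of \eqref{DN} vanishes for $v\in H^1_0(\Omega)$, so it depends on $v$ only through $\psi$. Take $v=\gamma\psi$ and use \eqref{decomp}.
\end{proof}

For $S\subset\overline\Omega$ put $S^T=\{x\in\Omega:d(x,S)<T\}$. We regard $L^2(S^T)$ as a subspace of $L^2(\Omega)$ and write $C(t)=\cos(t\sqrt A)$. The next lemma is the approximate controllability statement of the boundary control method, expressed in terms of $A$ and $\gamma$.

\begin{lemma}\label{control}
Let $T>0$, let $\cO\subset\Omega$ be open, and let $\Gamma\subset\omega$ be relatively open, both nonempty. Then
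\begin{align}
 L^2(\cO^T)&=\overline{\spann}\,\{C(t)v:|t|<T,\ v\in L^2(\cO)\},\label{interior}\\
 L^2(\Gamma^T)&=\overline{\spann}\,\{(C(t)-I)\gamma\phi:|t|<T,\ \phi\in H^{1/2}_\Gamma\}.\label{boundary}
\end{align}
\end{lemma}

\begin{proof}
We compare orthogonal complements. For $f\in L^2(\Omega)$ let $u(t)=C(t)f$, and let $u_\eps$ be the convolution of $u$ with a mollifier supported in $(-\eps,\eps)$. By the spectral theorem $u_\eps$ is smooth with values in $\dom A$, it satisfies $u_\eps''=-Au_\eps$, and $u_\eps(0)\to f$.

The function $f$ is orthogonal to the right-hand side of \eqref{interior} if and only if $u(t)=0$ on $\cO$ for $|t|<T$. If $f=0$ on $\cO^T$, this holds by finite propagation speed \eqref{speed}. Conversely, if it holds, then Theorem~\ref{ucp} gives $u_\eps(0)=0$ on $\cO^{T-\eps}$, and so $f=0$ on $\cO^T$.

The function $f$ is orthogonal to the right-hand side of \eqref{boundary} if and only if the even functions $t\mapsto(u(t),\gamma\phi)$, $\phi\in H^{1/2}_\Gamma$, are constant on $(-T,T)$. Equivalently, their second derivatives vanish there. If $v\in H^1_\Gamma(\Omega)$ has trace $\phi$, then \eqref{decomp} shows that $(u_\eps'',v)+\Phi(u_\eps,v)=(u_\eps'',\gamma\phi)$. The orthogonality is therefore equivalent to
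\begin{equation}\label{cauchy}
 (u_\eps''(t),v)+\Phi(u_\eps(t),v)=0\quad\text{for all }v\in H^1_\Gamma(\Omega),\ \eps>0,\ |t|<T-\eps .
\end{equation}
The left-hand side depends on $v$ only through its trace. If $f=0$ on $\Gamma^T$, then $u_\eps(t)$ vanishes near $\Gamma$ by \eqref{speed}. Cutting off $v$ near the support of its trace gives \eqref{cauchy}.

Conversely, assume \eqref{cauchy} and let $z\in\Gamma$. Take a ball $B$ centred at $z$ with $B\cap\partial\Omega\subset\Gamma$, so small that the coefficients extend to $\widetilde\Omega=\Omega\cup B$ subject to Assumption~\ref{A1}; see the Appendix. Functions in $C_0^\infty(\widetilde\Omega)$ restrict to elements of $H^1_\Gamma(\Omega)$. Thus the extension of $u_\eps(t)\in H^1_0(\Omega)$ by zero solves the wave equation in $\widetilde\Omega$ for $|t|<T-\eps$. It vanishes on the open set $B\setminus\overline\Omega$, whose closure contains $z$. The distance in $\widetilde\Omega$ from $x\in\Omega$ to this set is at most $d(x,z)$. By Theorem~\ref{ucp}, $u_\eps(0)=0$ on $\{z\}^{T-\eps}$. Since $z$ and $\eps$ were arbitrary, $f=0$ on $\Gamma^T$.
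\end{proof}

The last preparation is purely geometric. It uses only that $g$ is continuous, bounded and uniformly positive on $\overline\Omega$.

\begin{proposition}\label{rigidity}
Let $\sim$ be an equivalence relation on $\overline\Omega$ with compact classes such that
\begin{equation}\label{equidistant}
 d(x,K)=d(y,K)\quad\text{for every class $K$ and all }x\sim y .
\end{equation}
If the class of each point of $\omega$ is a singleton, then every class is a singleton.
\end{proposition}

\begin{proof}
For a given system of affine coordinates put $D(x)=\max\{|x-y|:y\sim x\}$.

{\bf Step 1.} We show that small classes are trivial. More precisely, suppose that a ball $B=B(x_0,R)\subset\Omega$ satisfies
\begin{equation}\label{ball}
 \tfrac{199}{200}|x-y|\leq d(x,y)\leq\tfrac{201}{200}|x-y|,\qquad D(x)\leq\tfrac R{20},\qquad x,y\in B .
\end{equation}
We claim that $D=0$ on $B(x_0,R/2)$. Otherwise take $x^0$ in this smaller ball with $D(x^0)>0$. Given $x^j$, choose $y^j\sim x^j$ with $|y^j-x^j|=D(x^j)$ and set $x^{j+1}=x^j+3(y^j-x^j)$. We show inductively that $x^{j+1}\in B(x_0,4R/5)$ and $D(x^{j+1})>2D(x^j)$. This will contradict \eqref{ball}.

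Put $\ell=D(x^j)$. The previous steps of the induction give $|x^{j+1}-x^0|\leq6\ell\leq3R/10$. So $x^{j+1}\in B(x_0,4R/5)$, and both $y^j$ and the class $K$ of $x^{j+1}$ lie in $B$. Suppose that $D(x^{j+1})\leq2\ell$. Then every $z\in K$ satisfies $\ell\leq|z-x^j|\leq5\ell$ and $(z-x^j)\cdot(y^j-x^j)\geq\ell^2$, whence
\[
 |z-y^j|^2\leq|z-x^j|^2-\ell^2\leq\tfrac{24}{25}|z-x^j|^2 .
\]
It follows that $d(y^j,K)\leq\frac{201}{199}\sqrt{24/25}\;d(x^j,K)<d(x^j,K)$, contrary to \eqref{equidistant}. This completes the induction and proves the claim.

{\bf Step 2.} We find an open set of singletons in $\Omega$. By Rademacher's theorem $\partial\Omega$ has a tangent hyperplane at some point of $\omega$. Choose affine coordinates in which this point is $0$, $g(0)=I$, and the tangent half-space of $\Omega$ is $\{x_n>0\}$. As $R\to0$,
\begin{equation}\label{blowup}
 d(x,y)=|x-y|+o(R)\quad\text{uniformly for }x,y\in\overline\Omega\cap B_R .
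\end{equation}
Indeed, almost minimizing paths stay in $B_{CR}$, where $g=I+o(1)$, so $d(x,y)\geq(1-o(1))|x-y|$. For the upper bound shift both points by $o(R)$ in the direction $e_n$, so that the segment between them lies in $\Omega$. By \eqref{comparable} the shifts cost $o(R)$.

We claim that $D(x)=o(|x|)$ as $x\to0$. Let $x^j\to0$, $R_j=|x^j|>0$ and $y^j\sim x^j$. By \eqref{equidistant}, $d(x^j,z)=d(y^j,z)$ for all $z\in\omega$. Taking $z=0$ shows that $|y^j|\leq CR_j$. Let $(\xi,\xi')$ be a limit point of $(x^j/R_j,y^j/R_j)$. Both $\xi$ and $\xi'$ lie in $\{x_n\geq0\}$. Each $\zeta$ with $\zeta_n=0$ is the limit of $z^j/R_j$ for suitable $z^j\in\omega$, so \eqref{blowup} gives $|\xi-\zeta|=|\xi'-\zeta|$. Hence $\xi=\xi'$, which proves the claim.

For small $R$ the ball $B(2Re_n,R)$ lies in $\Omega$ and satisfies \eqref{ball}. By Step 1 the interior $\cO$ of the set of points of $\Omega$ with singleton class is nonempty.

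{\bf Step 3.} Suppose that $\cO\neq\Omega$. Since $\Omega$ is connected, there is an open ball $B'\subset\cO$ with a boundary point in $\Omega\setminus\cO$. Choose affine coordinates in which this point is $0$ and $g(0)=I$. Then \eqref{blowup} holds again. By \eqref{equidistant} and continuity, $d(\cdot,z)$ is constant on classes for all $z\in\overline{B'}$. We repeat the argument of Step 2 with $\overline{B'}$ in place of $\omega$. Now $\xi,\xi'\in\R^n$ have the same distance from every point of a half-space, so again $\xi=\xi'$. Thus $D(0)=0$ and $D(x)=o(|x|)$. Step 1 applies to $B_R$ for small $R$ and gives $0\in\cO$, a contradiction.

Therefore $\cO=\Omega$. If $x\sim y$ in $\overline\Omega$, then $d(x,z)=d(y,z)$ for all $z\in\Omega$, and letting $z\to x$ gives $x=y$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{uniqueness}}]
Assume (ii). Then $J$ maps $H^1_0(\Omega_2)$ onto $H^1_0(\Omega_1)$ and preserves the forms and inner products. Hence $A_1J=JA_2$, and $J$ maps the solution $u_\lambda$ with trace $\phi$ for $\cL_2$ to the one for $\cL_1$. Now (i) follows from \eqref{DN}. In the rest of the proof we assume (i).

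{\bf Step 1.} We construct the unitary operator. The set $\rho(A_1)\cap\rho(A_2)$ is connected and contains $0$. By Lemma~\ref{weyl} and the identity theorem, (i) holds on all of it. Comparing the first two Taylor coefficients at $0$, and then the remainders, we find that the numbers
\begin{equation}\label{data}
 \Phi_i(\gamma_i\phi,\gamma_i\psi)\quad\text{and}\quad\big((A_i-\lambda)^{-1}\gamma_i\phi,\gamma_i\psi\big),\quad\lambda\in\C\setminus\R,
\end{equation}
do not depend on $i$. By Stieltjes inversion the same is true of $(b(A_i)\gamma_i\phi,\gamma_i\psi)$ for every bounded Borel function $b$. Hence
\[
 U:b(A_1)\gamma_1\phi\mapsto b(A_2)\gamma_2\phi,\qquad\phi\in H^{1/2}_\omega,
\]
extends to a linear isometry between the closed spans of these vectors. By \eqref{boundary} with $T\to\infty$, these spans are $L^2(\Omega_1)$ and $L^2(\Omega_2)$. So $U$ is unitary, $UA_1=A_2U$ and $U\gamma_1=\gamma_2$.

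{\bf Step 2.} Let $X$ be the disjoint union of $X_1=\overline\Omega_1$ and $X_2=\overline\Omega_2$. The Borel sets $S\subset X$ with
\[
 U\,\mathbf 1_{S\cap\Omega_1}=\mathbf 1_{S\cap\Omega_2}\,U,\quad\text{that is,}\quad UL^2(S\cap\Omega_1)=L^2(S\cap\Omega_2),
\]
form a $\sigma$-algebra $\Sigma$. Call a function $X\to\R$ \emph{admissible} if it is continuous and $\Sigma$-measurable. Write $x\sim y$ if all admissible functions agree at $x$ and $y$.

For nonempty open $\Gamma\subset\omega$, Step 1 and \eqref{boundary} show that the function which equals $d_i(\cdot,\Gamma)$ on $X_i$ is admissible. Letting $\Gamma$ shrink to $z\in\omega$, we see that the function $r_z$ which equals $d_i(\cdot,z)$ on $X_i$ is admissible. Its sublevel sets are compact, so all classes are compact. Its zero set consists of the two copies of $z$, so these are equivalent to no other points.

We claim that every class $K$ meets both $X_1$ and $X_2$, and that the function $d_K$ which equals $d_i(\cdot,K\cap X_i)$ on $X_i$ is admissible. Fix $x_0\in K$ and $z\in\omega$. As $X$ is second countable, there are admissible functions $f_1,f_2,\dots$ such that the open sets $\{f_j\neq f_j(x_0)\}$ cover $X\setminus K$. The function
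\[
 f=|r_z-r_z(x_0)|+\sum_j2^{-j}\min\{1,|f_j-f_j(x_0)|\}
\]
is admissible, has compact sublevel sets, and vanishes exactly on $K$. For $\eps>0$ the open sets $\cO_{i,\eps}=\{f<\eps\}\cap\Omega_i$ satisfy $UL^2(\cO_{1,\eps})=L^2(\cO_{2,\eps})$. One of them is nonempty, hence both are. By compactness $K$ meets $X_1$ and $X_2$. By Step 1 and \eqref{interior}, $UL^2(\cO_{1,\eps}^T)=L^2(\cO_{2,\eps}^T)$ for all $T>0$. So the function which equals $d_i(\cdot,\cO_{i,\eps})$ on $X_i$ is admissible. Again by compactness it converges pointwise to $d_K$ as $\eps\to0$. This proves the claim.

{\bf Step 3.} By Step 2 the restriction of $\sim$ to each $X_i$ satisfies the hypotheses of Proposition~\ref{rigidity}. Each class therefore consists of one point $x\in X_1$ and one point $F(x)\in X_2$. This defines a bijection $F$ which fixes $\omega$. For $K=\{x',F(x')\}$ the equality $d_K(x)=d_K(F(x))$ reads
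\[
 d_1(x,x')=d_2(F(x),F(x')).
\]
Thus $F$ is an isometry. By \eqref{comparable} it is locally bi-Lipschitz, and by invariance of domain it maps $\Omega_1$ onto $\Omega_2$. At interior points $d_i(x,x+\xi)=|g_i(x)^{1/2}\xi|+o(|\xi|)$. This gives the first identity in \eqref{laws} wherever $F$ is differentiable.

{\bf Step 4.} Since the functions $d_K$ are admissible, $S\sqcup F(S)\in\Sigma$ for every $d_1$-ball $S$, and hence for every Borel set $S\subset X_1$. This means that $U^*\mathbf 1_{F(S)}=\mathbf 1_SU^*$. By the change of variables formula,
\[
 Vv=\big(|\det F'|\,(m_2\circ F)/m_1\big)^{1/2}\,(v\circ F)
\]
defines a unitary operator with the same property. So $U^*V^{-1}$ is unitary and commutes with all multiplications by indicator functions. It is therefore multiplication by a function of modulus one. Hence $J:=U^*$ has the form $Jv=\kappa\cdot(v\circ F)$, and the second identity in \eqref{laws} holds.

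From $A_1J=JA_2$ it follows that $J$ maps $H^1_0(\Omega_2)=\dom A_2^{1/2}$ onto $H^1_0(\Omega_1)$ and preserves the forms on these spaces. Moreover $J\gamma_2=\gamma_1$. By \eqref{decomp} and \eqref{data}, $J$ maps $H^1_\omega(\Omega_2)$ onto $H^1_\omega(\Omega_1)$ and preserves traces and forms. This proves (ii). Applying $J$ to cutoff functions shows that $\kappa\in H^1_{\rm loc}(\Omega_1)$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor}}]
(a) We use (ii) for the original, unshifted forms. Let $\widetilde\Omega=\Omega_1\cup B$ be as in the proof of Lemma~\ref{control}, with $\Gamma=\omega$. Let $\zeta\in C_0^\infty(\widetilde\Omega)$ and $S=\supp\zeta\cap\overline\Omega_1$. Then $F(S)$ is a compact subset of $\Omega_2\cup\omega$, so there is a smooth $\chi\in H^1_\omega(\Omega_2)$ which equals $1$ near $F(S)$. Near $S$ the function $\kappa$ equals $J\chi$, so there it belongs to $H^1$ and has trace $1$. Moreover
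\[
 \Phi_1(J\chi,\zeta)=\Phi_2(\chi,J^{-1}\zeta)=0,
\]
because $J^{-1}\zeta$ vanishes outside $F(S)$. Thus $\kappa-1$, extended by zero, is a solution of $\cL_1u=0$ in $H^1_{\rm loc}(\widetilde\Omega)$ which vanishes on $B\setminus\overline\Omega_1$. Theorem~\ref{ucp}, applied to this stationary wave, gives $\kappa=1$. The formulas now follow from \eqref{laws}.

(b) Consider the group of all surjective isometries of $(\overline\Omega_1,d_1)$ which fix $\omega$ pointwise. The closures of its orbits are compact, form a partition, and satisfy \eqref{equidistant}. By Proposition~\ref{rigidity} the group is trivial.

(c) By (a), $|\det F'|=1$ and $\sigma_1F'F'^\top=(\sigma_2\circ F)I$. Taking determinants gives $\sigma_2\circ F=\sigma_1$, so $F'$ is orthogonal almost everywhere. Hence $F$ and $F^{-1}$ are locally $1$-Lipschitz in $\Omega_1$, and $F$ is an isometry for the distance belonging to $g=I$. The argument for (b) gives $F=\mathrm{id}$.
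\end{proof}

\begin{remark}
For comparison with \cite{HL26} we note that the proof also covers interior data. Let two closed connected smooth manifolds carry Riemannian metrics and positive densities which have Osgood moduli in charts. Suppose that they share a nonempty open set $\cO$ on which the measures agree, and that the heat kernels of the weighted Laplacians agree on $(0,\infty)\times\cO\times\cO$. Then the manifolds are isometric. In fact, $(b(A_i)u,v)$ does not depend on $i$ for $u,v\in L^2(\cO)$, so Steps 1--3 in the proof of Theorem~\ref{uniqueness} apply with $L^2(\cO)$, $\cO$ and \eqref{interior} in place of $\gamma H^{1/2}_\omega$, $\omega$ and \eqref{boundary}. The coordinate arguments for Theorem~\ref{ucp} and Proposition~\ref{rigidity} are local, and an open set of singletons is given from the start.
\end{remark}

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
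\setcounter{equation}{0}

Here $\Omega$ is a domain as in Assumption~\ref{A2} on which Assumption~\ref{A1} holds. For Sobolev spaces and traces we refer to \cite{M00}.

\subsection*{Forms and distances on Lipschitz domains}
Traces are defined locally. By means of cutoff functions, the results for bounded domains show that every $\phi\in H^{1/2}_\omega$ is the trace of a function in $H^1(\Omega)$, and that $H^1_0(\Omega)$ consists of the functions with trace zero.

Since $\mu$ is subadditive, a real function $f$ with modulus $\mu$ on $\overline\Omega$ extends to $\R^n$ with the same modulus by $x\mapsto\inf_y(f(y)+\mu(|x-y|))$. Truncation keeps the extension bounded. In this way we extend $m$ and the real and imaginary parts of the entries of $\ba$, keeping $\ba$ Hermitian, and we extend $a_j$ and $a$ by zero. If $B$ is a small ball centred on $\partial\Omega$, then Assumption~\ref{A1} holds on $\Omega\cup B$ with $E/2$ and a multiple of $\mu$.

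The antisymmetric matrix $\Imag\ba=(\Imag a_{jk})$ is a uniform limit of smooth antisymmetric matrices $(s_{jk})$, each with bounded derivatives. For these and $u\in C_0^\infty(\Omega)$,
\[
 \sum_{j,k}\int s_{jk}\partial_ku\,\overline{\partial_ju}\,dx=-\sum_{j,k}\int(\partial_js_{jk})(\partial_ku)\overline u\,dx .
\]
This yields G\aa rding's inequality $\Phi(u,u)\geq\frac E2\int|\nabla u|^2dx-C(u,u)$ on $H^1_0(\Omega)$. So $\Phi$ is closed and semibounded there, and $A$ is selfadjoint.

The metric $g$ is bounded and uniformly positive. Near any point of $\overline\Omega$, two points of $\Omega$ can be joined within $\Omega$ by a path of length comparable to their Euclidean distance. Thus there is $c>0$ such that
\begin{equation}\label{comparable}
 d(x,y)\geq c|x-y|\ \text{ on }\overline\Omega,\qquad d(x,y)\leq C|x-y|\ \text{ locally on }\overline\Omega .
\end{equation}
In particular $d$ induces the Euclidean topology, and closed $d$-bounded sets are compact.

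\subsection*{Finite propagation speed}
Let $A\geq0$. If $f_1,f_2\in L^2(\Omega)$ vanish outside sets $S_1,S_2$ at distance $R=d(S_1,S_2)>0$, then
\begin{equation}\label{speed}
 \big(\cos(t\sqrt A)f_1,f_2\big)=0,\qquad|t|<R .
\end{equation}
For a nonnegative selfadjoint operator on a metric measure space, this property is equivalent to the validity, for all such $f_1,f_2$, of the Davies--Gaffney estimate
\[
 |(e^{-tA}f_1,f_2)|\leq e^{-R^2/(4t)}\|f_1\|\,\|f_2\|,\qquad t>0;
\]
see \cite[Section~3]{CS08}. We verify the estimate by the usual weighted argument. For $k>0$ the bounded function $\xi=k\min\{d(\cdot,S_1),R\}$ satisfies $(\Real\ba)\nabla\xi\cdot\nabla\xi\leq k^2m$ almost everywhere. For $u=e^{-tA}f_1$ we get
\begin{align*}
 \frac12\frac d{dt}\|e^\xi u\|^2&=-\Real\Phi(u,e^{2\xi}u)\\
 &=-\Phi(e^\xi u,e^\xi u)+\int_\Omega\big((\Real\ba)\nabla\xi\cdot\nabla\xi\big)|e^\xi u|^2dx\leq k^2\|e^\xi u\|^2 .
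\end{align*}
Hence $|(e^{-tA}f_1,f_2)|\leq e^{k^2t-kR}\|f_1\|\|f_2\|$, and we take $k=R/(2t)$.

\end{document}
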